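\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{quoted}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Singly Periodic Helicoids of Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge1$ and every angle greater than $\pi$, we construct a complete, embedded minimal surface in $\R^3$ that is invariant under a screw motion through that angle, and whose quotient has genus $g$ and two helicoidal ends. The surface contains a vertical line and, in each period, two horizontal lines, one of which is an entire level set. For such surfaces the range of angles is sharp in every genus. The angle $2\pi$ gives translation-invariant helicoids with any number of handles per period.
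\end{abstract}

\maketitle

\section*{Introduction}

In this paper we show that a singly periodic helicoid can carry any number of handles per period. Let $X,Y,Z$ be the coordinate axes of $\R^3$. In cylindrical coordinates, let $\sigma_t$ be the screw motion $(r,\theta,z)\mapsto(r,\theta+t,z+t)$, and let $H=\bigcup_t\sigma_tX$ be the helicoid. We prove that \emph{for every $g\geq1$ and every $h>\pi/2$ there is a complete, properly embedded, $\sigma_{2h}$-invariant minimal surface whose quotient by $\sigma_{2h}$ has genus $g$ and two ends, asymptotic to those of $H/\sigma_{2h}$.} The surface meets $H$ exactly along $Z$ and the lines $\sigma_{jh}X$, $j\in\Z$, and the line $\sigma_hX$ is an entire level set. By a theorem of Hoffman and White \cite{HW2}, no such surface exists when $h\le\pi/2$. When $h=\pi$, the motion $\sigma_{2h}$ is a vertical translation.

The surfaces are limits, as $R\to\infty$, of periodic minimal surfaces in $\Sp^2(R)\times\R$ constructed by Hoffman, Traizet and White \cite{HTW}. In Section~1 we determine what those surfaces look like far from their axes. The answer, given in Theorem~1, is a pair of graphs, possibly joined along a horizontal geodesic by handles that drift away as $R$ grows.

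The main step is to show that no handle drifts away. This is Theorem~2 of Section~2. In Section~3 we pass to the limit and obtain the result above, in precise form, as Theorem~3.

\bigskip

The first example, with $g=1$ and $h=\pi$, is due to Hoffman, Karcher and Wei \cite{HKW}; uniqueness theorems for it are proved in \cite{FM,WHW,AFM}. Weber, Hoffman and Wolf \cite{WHW}, and Hoffman and White \cite{HW1}, constructed genus-one examples for all $h>\pi/2$. In higher genus, Traizet and Weber \cite{TW} found examples for $h$ sufficiently close to $\pi/2$, where the surfaces degenerate to a parking garage structure. Freese \cite{F} found further families near limits of the same kind. At the other extreme, \cite{HTW} produces nonperiodic helicoids of every genus. That paper notes that the periodic surfaces also have limits in $\R^3$, but it determines the genus of the limit only in the nonperiodic case. As far as we know, existence for $g\ge2$ was open between these two extremes, and in particular for $h=\pi$. (One can of course divide a known example by a multiple of its period. Our surfaces do not arise in that way: $2h$ is their least period.)

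We owe to \cite{HTW} the approximating surfaces and the plan of attack: a parity count, the vanishing of a horizontal flux around escaping handles, a lower bound for their vertical flux, and Alexandrov reflection near the equator. Two things are particular to the periodic problem. First, the same boundary can be spanned at a large distance by helicoids of two different pitches, one of which is a vertical plane when $h=\pi$, and the wrong one must be excluded. Second, each sheet is conformally close to a strip of finite width. This gives an approximation by Green's functions whose error is a negative power of the distance to the axis, while the forces are only logarithmically small. We can therefore treat whole clusters of handles at once, without resolving them into catenoids.

\section{Determination of the Structure Far from the Axes}

Fix $g\ge1$ and $h>\pi/2$. Throughout, $R\geq 1$, and $C$ denotes a positive constant that does not depend on $R$.

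\subsection{The surfaces in $\Sp^2\times\R$}

On the sphere $\Sp^2(R)$ minus two poles $O,O^*$ we use the Mercator coordinate $w=s+i\theta$, in which the metric is
\[
\lambda^2|dw|^2,\qquad \lambda=R/\cosh s .
\]
The pole $O$ is at $s=-\infty$. The function $\lambda$ is comparable to the distance to the nearer pole, and $|\partial_s\log\lambda|\le1$.

In $\Sp^2(R)\times\R$, the \emph{axes} $Z,Z^*$ are the vertical lines through the poles. The great circles $X$ and $Y$ lie at height $z=0$ and are given by $\theta\in\pi\Z$ and $\theta\in\frac\pi2+\pi\Z$. We write $\rho_X,\rho_Y,\rho_Z$ for the $180^\circ$ rotations about $X,Y,Z$, and $\mu$ for the reflection $s\mapsto-s$. The motion $\sigma_t$ is defined as in $\R^3$. For $\kappa>0$, the helicoid $H_\kappa$ is the closure of $\{\theta-z/\kappa\in\pi\Z\}$. It is a minimal annulus, and we put $H=H_1$.

We will use the following part of \cite[Theorem~2]{HTW}.

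\begin{quoted}[Hoffman, Traizet, White]
For all $R,\kappa,h>0$ and $g\geq1$, there are two compact, orientable, embedded minimal surfaces of genus $2g$ in $\Sp^2(R)\times[-h,h]$ with these properties.
\begin{enumerate}
\item[(a)] The boundary consists of the two great circles at heights $\pm h$ that meet $H_\kappa$ orthogonally at points of $Z$ and $Z^*$.
\item[(b)] The interior meets $H_\kappa$ exactly in $X$ and in the parts of $Z$ and $Z^*$ where $|z|<h$.
\item[(c)] Each surface is invariant under $\mu$ and under $\rho_Y$, which preserves its orientation. It meets $Y$ in exactly $4g+2$ points.
\item[(d)] Near $O$, the part of each surface on a given side of $H_\kappa$ consists of two opposite quadrants bounded by $X\cup Z$. The two surfaces realize the two possible pairs of quadrants.
\end{enumerate}
Each surface extends by Schwarz reflection to a complete, properly embedded minimal surface.
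\end{quoted}

We take $\kappa=h/(h-\pi/2)$, so that the boundary circles are $\sigma_{\pm h}X$. Let $M$ be one of the two surfaces, and let $\widehat M=\bigcup_j\sigma_{2jh}M$ be its extension. Let $S$ be the part of the interior of $M$ in the region $0<\theta-z/\kappa<\pi$. Then $M$ is the closure of $S\cup\rho_ZS$.

On that region $\theta$ is real-valued, so we may regard $S$ as lying over the $w$-plane. It is bounded by segments of the axes and by four open semicircles, the \emph{boundary arcs}, on which $(\theta,z)$ is constant:
\[
X^+:(0,0),\qquad L^+:(h,h),\qquad X^-:(\pi,0),\qquad L^-:(\pi-h,-h).
\]
Let $\bar S$ be the union of $S$ and the boundary arcs. It is invariant under $\mu$ and under
\[
\rho_Y(s,\theta,z)=(s,\pi-\theta,-z).
\]
It meets the semicircle $Y^+=\{\theta=\pi/2,\ z=0\}$ in $2g$ points. These are isolated fixed points of $\rho_Y$, so the intersections are orthogonal.

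By (d) we may, and do, choose $M$ as follows: \emph{the quadrant of $S$ at $O$ that is adjacent to $X^+$ is adjacent to the upper half of $Z$ if $g$ is even, and to the lower half if $g$ is odd.}

\subsection{First properties of $S$}

Let $A$ denote the second fundamental form.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] $0<\theta-z<\pi$ on $S$. Hence $\widehat M\cap H$ consists of the axes and the circles $\sigma_{jh}X$, $j\in\Z$.
\item[(ii)] The quotient $Q$ of the closure of $S$ by $\rho_Y$ is a closed disk. Its four sides are the images of $X^+$, $L^+$ and the two axes.
\item[(iii)] Every piecewise smooth compact region $\Sigma$ in the closure of $S$ satisfies
\[
\area(\Sigma)\le\int_{\partial\Sigma}\bigl(|z|+\lambda|\theta-\pi/2|\bigr).
\]
\item[(iv)] $\int_M|A|^2\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we argue as in \cite[\S2]{HW2}. Since $M$ is smooth along the axes, $\theta$ extends continuously to the closure of $S$, provided that $O$ and $O^*$ are each counted twice, once for each quadrant. The function $\theta-z$ equals $0$ on $X^+$ and $L^+$ and equals $\pi$ on $X^-$ and $L^-$, endpoints included. Its level sets are half-helicoids bounded by the axes.

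If (i) failed, $\theta-z$ would attain its maximum or its minimum at a point of $S$, or at a point of an axis that is not a corner. There $S$ would be tangent to a half-helicoid and lie on one side of it. By the strong maximum principle or its boundary version, $M$ would lie in a helicoid. This is impossible, because $M$ has positive genus.

We have $\chi(M)=-4g$, and $\rho_Y$ has $4g+2$ fixed points on $M$. So $M/\rho_Y$ has Euler characteristic $1$ and is a disk. The image in it of $X$ and the axes is a simple arc joining two boundary points. This arc cuts the disk into $Q$ and $\rho_ZQ$, which proves (ii).

The fields $\partial_z$ and $\partial_\theta$ are orthogonal Killing fields. Hence the divergence of $z\partial_z+(\theta-\pi/2)\partial_\theta$ along $S$ is
\[
|\nabla z|^2+\lambda^2|\nabla\theta|^2\ge1 .
\]
The first variation formula gives (iii). If $\Sigma$ meets an axis, we apply the formula on $\{\lambda\ge\varepsilon\}$ and let $\varepsilon\to0$.

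In particular, $\area(M)\le CR^2$. The boundary of $M$ is geodesic, and the ambient sectional curvatures are at most $R^{-2}$. The Gauss equation and the Gauss--Bonnet theorem now give $\frac12\int_M|A|^2\le R^{-2}\area(M)+8\pi g$, which is (iv).
\end{proof}

\subsection{Flat points and steep points}

Call a point of $\bar S$ \emph{flat} if its tangent plane makes an angle less than $1/100$ with the horizontal. Call it \emph{steep} if $h=\pi$, the point is within distance $1$ of $\{\theta=0\}$ or $\{\theta=\pi\}$, and its tangent plane makes an angle less than $1/100$ with $\{\theta=\mathrm{const}\}$.

By the curvature estimate of Choi and Schoen \cite{CS}, there is an $\varepsilon_0>0$ with the following property. If $\ell$ is large, $R\ge\ell^2$, and
\begin{equation}\label{small}
\int_{\widehat M\cap B(x,\ell)}|A|^2<\varepsilon_0,
\end{equation}
then $|A|\le C/\ell$ on $\widehat M\cap B(x,\ell/2)$. Call $x\in\bar S$ \emph{regular} if $\lambda(x)\ge\ell^2$ and \eqref{small} holds.

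\begin{lemma}\label{dichotomy}
If $\ell$ is sufficiently large, independently of $R$, then every regular point is flat or steep.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $x$ for a sequence $\ell\to\infty$. After passing to a subsequence, larger and larger intrinsic disks of $\widehat M$ centered at $x$ converge smoothly to a plane $\Pi\subset\R^3$, which is not horizontal.

Follow the curve of steepest slope through $x$, in both directions, until it leaves $\bar S$. Since $|z|\le h$ on $\bar S$, the resulting arc has bounded length. It joins two boundary arcs at different heights. Since $\lambda(x)\to\infty$, the variation of $\theta$ along it tends to zero, so $\theta$ has the same value on these two boundary arcs.

This happens only if $h=\pi$ and the boundary arcs are $X^-,L^+$ or $X^+,L^-$. Then $\Pi$ is the vertical plane containing their limits. So $x$ is steep for large $\ell$, a contradiction.
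\end{proof}

We fix such an $\ell$. A connected set of regular points is entirely flat or entirely steep. A point of $S\cap Y^+$ is neither flat nor steep.

\subsection{The two sheets}

We now take a sequence of radii $R=R_n\to\infty$, and suppress the index $n$. We identify points of $Y^+$ with their projections to the $w$-plane. In this subsection, distances in that plane are measured in the metric $\lambda^2|dw|^2$.

\begin{theorem}\label{structure}
After passing to a subsequence, there is a constant $\Lambda$ for which the following holds. Let
\[
P=S\cap Y^+\cap\{\lambda\ge\Lambda\},\qquad
\Omega=\{w:\ \lambda(w)\ge\Lambda,\ \operatorname{dist}(w,P)\ge\Lambda\}.
\]
\begin{enumerate}
\item[(i)] The number of points of $P$ is constant and divisible by $4$. If it is not zero, then $\min_P\lambda\to\infty$.
\item[(ii)] The part of $\bar S$ over $\Omega$ is $U\cup\rho_YU$, where $U$ is the graph of a function $f$ on $\Omega\cap\{0\le\theta\le h\}$. Here $f=0$ on $\theta=0$, $f=h$ on $\theta=h$, and every point of $U$ is flat. Wherever both graphs are defined, $U$ lies above $\rho_YU$.
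\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{basic}(iv), the integral of $|A|^2$ over $\widehat M\cap\{|z|\le h+\ell\}$ is bounded. So the points of $\bar S$ where \eqref{small} fails are covered by a bounded number of balls of radius $2\ell$. Also, $\theta$ is bounded on $\bar S$.

Pass to a subsequence, merge those balls that stay at bounded distance from one another, and take $\Lambda$ large. We obtain finitely many open disks $D_j$ of radius $\Lambda$ in the $w$-plane with the following properties.
\begin{itemize}
\item Every point of $\bar S$ over $\Omega'=\{\lambda\ge\Lambda\}\setminus\bigcup D_j$ is regular.
\item The distances between the disks, and the values of $\lambda$ on them, tend to infinity.
\item Each disk is centered on one of the lines $\theta=0,\,h,\,\pi/2,\,\pi-h,\,\pi$, or else its distance from all these lines tends to infinity.
\item The family of disks is invariant under $\theta\mapsto\pi-\theta$.
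\end{itemize}
For large $n$ these properties survive any fixed increase of $\Lambda$. The points of $P$ lie in disks centered on $\theta=\pi/2$.

Consider the slice $\Gamma=\bar S\cap\{\lambda=\Lambda,\ s<0\}$. It is a transverse intersection with four endpoints. The coordinate $\theta$ is strictly monotone on its flat components, and $z$ is strictly monotone on its steep ones. So $\Gamma$ consists of two arcs. They miss $Y^+$, so neither is invariant under $\rho_Y$. This leaves two possibilities:
\begin{align*}
\text{Type I:}&\quad\text{the arcs join $X^+$ to $L^+$ and $X^-$ to $L^-$;}\\
\text{Type II:}&\quad\text{the arcs join $X^+$ to $L^-$ and $X^-$ to $L^+$.}
\end{align*}
Let $g'$ be the number of points of $S\cap Y^+$ with $s<0$ and $\lambda<\Lambda$. By the symmetry $\mu$, the set $P$ has $2(g-g')$ points. We may assume that $g'$ and the type do not depend on $n$.

\begin{claim}
$\Gamma$ is of Type I if and only if $g'\equiv g\pmod 2$.
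\end{claim}

To see this, let $\Sigma$ be the closure of $S\cap\{\lambda<\Lambda,\ s<0\}$, with $O$ counted twice. It is a compact orientable surface on which $\rho_Y$ has exactly $g'$ fixed points. Hence $g'$, $\chi(\Sigma)$ and the number of boundary curves of $\Sigma$ all have the same parity.

The upper half of $Z$ leads to $L^+$, and the lower half leads to $L^-$. If $g$ is even, our choice of $M$ therefore gives two boundary curves for Type I and one for Type II. If $g$ is odd, it gives one for Type I and two for Type II. The claim follows.

\smallskip
\emph{Exclusion of Type II.} The lines $\theta=0,\,h,\,\pi-h,\,\pi$ divide $\Omega'$ into connected sectors. Over each sector, the flat points of $\bar S$ form a finite covering. The covering is trivial, because its sheets are ordered by height, and its degree can be read off from $\Gamma$.

Suppose that $\Gamma$ is of Type II. Since $\theta$ is monotone on flat arcs, the degree is zero over the sector that contains the line $\theta=\pi/2$. There are no steep points near that line. So $S$ has no points over $\partial D_j$ when $D_j$ is centered on it. As $M$ is connected, $S$ has no points over such a $D_j$ either. Then $P$ is empty and $g'=g$, which contradicts the claim.

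Thus $\Gamma$ is of Type I. By the claim $g-g'$ is even, and (i) follows.

\smallskip
\emph{The surface over $\Omega'$.} Arcs of Type I cannot be steep. So the degree over each sector is the number of the intervals $(0,h)$ and $(\pi-h,\pi)$ that contain its values of $\theta$.

A flat sheet can end only on a boundary arc. The jumps of the degree therefore show that all four boundary arcs are flat over $\Omega'$. By Lemma~\ref{basic}(i), a sheet that ends on $X^+$ or $L^+$ is the highest one there, and a sheet that ends on $X^-$ or $L^-$ is the lowest. Hence the flat points over $\Omega'$ form two graphs $U$ and $\rho_YU$ as in (ii).

Suppose there were a steep point over $\Omega'$ at distance at least $1$ from $\partial\Omega'$. The curve $s=\mathrm{const}$ through it is almost vertical. It would reach a steep point of a boundary arc after moving horizontally by less than $1$, and there is no such point over $\Omega'$. So, after increasing $\Lambda$ by $1$, all points over $\Omega'$ are flat.

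\smallskip
\emph{Removal of the disks that miss $P$.} Let $D=D_j$ meet the strip $0\le\theta\le h$ and contain no point of $P$. The curve $\gamma$ of $U$ over $\partial D$ is closed, or is an arc with both ends on $X^+$ or both ends on $L^+$.

The connected set $U$ projects injectively into the disk $Q$, and it meets both of the sides $X^+$ and $L^+$. So $\gamma$ cuts off from $Q$ a subdisk whose interior misses the image of $U$. The preimage of this subdisk lies over the closures of $D$ and its mirror image, and so contains no fixed point of $\rho_Y$. It therefore consists of two disks. One of them lies over $\bar D$ and is bounded by $\gamma$, together with a segment of a boundary arc if $\gamma$ is not closed.

After reflecting in that segment if necessary, we have a minimal disk whose boundary is a graph over the convex curve $\partial D$. By Rad\'o's argument the disk is a graph. The vertical component $\nu_3>0$ of its unit normal $\nu$ satisfies
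\[
\Delta\nu_3=-\bigl(|A|^2+\operatorname{Ric}(\nu,\nu)\bigr)\nu_3\le0 ,
\]
so $\nu_3$ attains its minimum on the boundary. Hence the disk is flat, and $U$ extends across $D$.

Since $M$ is connected, nothing but the extensions of $U$ and $\rho_YU$ lies over the disks that miss $P$. Each remaining disk lies within distance $2\Lambda$ of a point of $P$. Doubling $\Lambda$ gives (ii).
\end{proof}

\section{Confinement of the Handles}

\begin{theorem}\label{confine}
In Theorem~\ref{structure}, the set $P$ is empty.
\end{theorem}

Suppose that $P$ is not empty, and put $d=\min_P\lambda$. Then $d\to\infty$ and $d\le R$.

The argument has four steps. In Section~2.1 we group the points of $P$ into clusters and approximate $\theta-f$ by a combination of Green's functions, one for each cluster. In Section~2.2 we show that the coefficient of the first cluster is at least of order $1/\log d$, which is much larger than the error. If there are several clusters, the first one is then subject to a nonzero horizontal force, and Section~2.3 shows that this is impossible. If there is only one, we show in Section~2.4 that it has at most three points, contrary to Theorem~\ref{structure}(i).

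In this section, distances and derivatives in the $w$-plane refer to the \emph{Euclidean} metric $|dw|^2$. All statements are for large $n$.

\subsection{Approximation by Green's functions}

Label the points of $P$ by increasing $s$. Pass to a subsequence along which, for each pair $p\neq p'$, the ratio $\log|p-p'|/\log d$ has a limit in $[-\infty,\infty]$. Put $p$ and $p'$ in the same \emph{cluster} if this limit is negative. The clusters partition $P$ into strings of consecutive points, and $\mu$ permutes them.

Let $p_j=s_j+i\pi/2$, $1\le j\le m$, be the midpoints of the clusters, with $s_1<\dots<s_m$. Then
\[
s_1=-s_m,\qquad \lambda(p_j)\ge d,\qquad \lambda(p_1)\le2d .
\]
Fix $\beta>0$, with $\beta\le\min(1/5,\pi/2h)$, so small that every cluster has diameter at most
\[
\eta=d^{-\beta}.
\]
Let $\tau$ be the least of the numbers $1/\log d$ and $\frac14|p_i-p_j|$, $i\ne j$. Then
\begin{equation}\label{tau}
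\tau\to0,\qquad \log(1/\tau)=o(\log d).
\end{equation}
Finally, put $t(w)=\min(1,|w-p_1|,\dots,|w-p_m|)$.

The function $u=\theta-f$ satisfies $0\le u\le\pi$ and vanishes on the sides of the strip $0\le\theta\le h$. By Schwarz reflection it extends across both sides as an odd function. The minimal surface equation is
\[
\operatorname{div}(\nabla f/W)=0,\qquad W=(1+\lambda^{-2}|\nabla f|^2)^{1/2}.
\]
It is uniformly elliptic, because $U$ is flat.

Let $w$ be a point of the strip with $t(w)\ge2\eta$ and $\lambda(w)\ge\sqrt d$. The disks removed around $P$ have Euclidean radius $O(1/d)$. So $f$ is defined, with bounded oscillation, on the disk of radius $t/2$ about $w$. Interior estimates and the identity $\Delta f=\nabla f\cdot\nabla\log W$ give
\begin{equation}\label{interior}
|\nabla^kf|\le Ct^{-k}\quad(k=1,2,3),\qquad
|\Delta u|+t|\nabla\Delta u|\le C\lambda^{-2}t^{-4}.
\end{equation}

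The Green's function of the strip, normalized to behave like $-\log|w-w'|$, is
\[
G(w,w')=\log\left|\frac{\sinh\bigl(\pi(w-\overline{w'})/2h\bigr)}{\sinh\bigl(\pi(w-w')/2h\bigr)}\right|.
\]
Its gradient is at most $C/\min(1,|w-w'|)$, and $G\le Ce^{-\pi|s-s'|/h}$ when $|s-s'|\ge1$. Put $G_j=G(\cdot,p_j)$. On the line $\theta=\pi/2$,
\begin{equation}\label{online}
G_j=\frac12\log\left(1+\frac{\sin^2(\pi^2/2h)}{\sinh^2(\pi(s-s_j)/2h)}\right),
\end{equation}
which is a decreasing function of $|s-s_j|$.

\begin{lemma}\label{green}
There are real numbers $q_j=O(1/\log d)$ such that the function $v=u-\sum_jq_jG_j$ satisfies
\[
|\nabla^kv|\le C\eta\,t^{-k-1}\qquad(k=0,1,2)
\]
wherever $12\eta\le t\le2\tau$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a standard cutoff function that vanishes where $t\le2\eta$ or $\lambda\le\sqrt d$, and equals $1$ where $t\ge3\eta$ and $\lambda\ge3\sqrt d$. Then $\varphi u$ has compact support in the closed strip and vanishes on its sides. Write
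\[
-\Delta(\varphi u)=-\varphi\Delta u+\psi_0+\psi_1+\dots+\psi_m ,
\]
where the $\psi_j$ collect the terms that contain derivatives of $\varphi$, as follows.

For $j\ge1$, the function $\psi_j$ is supported in $|w-p_j|\le3\eta$. It is $O(\eta^{-2})$ by \eqref{interior}, so $\int|\psi_j|\le C$. The function $\psi_0$ is bounded, and is supported in the two rectangles of bounded size where $\sqrt d\le\lambda\le3\sqrt d$. Put $q_j=\frac1{2\pi}\int\psi_j$ for $j\geq1$.

Apply Green's formula to $\varphi u$ at a point $w$ with $6\eta\le t(w)\le3\tau$. At such a point $\varphi=1$ and $\lambda\ge d/2$. There are three kinds of terms.
\begin{itemize}
\item The term $\varphi\Delta u$ contributes $O(d^{-1}\eta^{-4})=O(\eta)$, by \eqref{interior}.
\item The support of $\psi_0$ is at distance at least $\frac12\log d-C$ from $w$ in the variable $s$. It contributes $O(d^{-\pi/2h})=O(\eta)$.
\item For $j\ge1$, the term $\psi_j$ contributes $q_jG_j(w)+O(\eta/t)$.
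\end{itemize}
Thus $|v|\le C\eta/t$ in this region. Moreover $\Delta v=\Delta u$ there, so \eqref{interior} gives $|\Delta v|+t|\nabla\Delta v|\le C\eta t^{-3}$. Interior estimates on disks of radius $t/2$ now give the bounds for the derivatives of $v$.

To bound the coefficients, choose $j$ with $|q_j|$ largest, and evaluate $u$ at a point with $|w-p_j|=\sqrt\eta$. There $G_j=\frac\beta2\log d+O(1)$ and $v=o(1)$. For $i\ne j$ we have $G_i=o(\log d)$, by \eqref{tau}. Since $|u|\le\pi$, it follows that $q_j=O(1/\log d)$.
\end{proof}

\subsection{The vertical flux of a cluster}

Let $\Sigma_j$ be the part of $S$ over the disk $|w-p_j|\le\tau$. It is compact. Its boundary consists of a curve $\gamma_j\subset U$ and the curve $\rho_Y\gamma_j$.

\begin{lemma}\label{flux}
We have $q_j\ge-C\eta/\tau$ for all $j$, and $q_1\ge1/(C\log d)$.
\end{lemma}

\begin{proof}
Let $\mathbf n$ be the outer unit normal of the circle $|w-p_j|=\tau$. By Lemma~\ref{green} and \eqref{interior}, the flux of $\partial_z$ through $\gamma_j$ is
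\begin{equation}\label{Fj}
F_j=\oint\frac{\mathbf n\cdot\nabla f}{W}\,|dw|=2\pi q_j+O(\eta/\tau).
\end{equation}
Lemma~\ref{green} and \eqref{tau} also give $u=o(1)$ on this circle. So $z=\pi/2+o(1)$ on $\gamma_j$, and $z=-\pi/2+o(1)$ on $\rho_Y\gamma_j$. Since $z$ is harmonic on $\Sigma_j$,
\[
F_j=\int_{\Sigma_j\cap\{z=c\}}|\nabla^Sz|\ \ge0
\]
for almost every $c\in(-1,1)$. This proves the first assertion.

For $0<c<1$, let $a(c)$ be the area of $\Sigma_1\cap\{|z|<c\}$, and let $l(c)$ be the length of $\Sigma_1\cap\{|z|=c\}$. We have $a(c)>0$, because $\Sigma_1$ contains a point of $P$. By Lemma~\ref{basic}(iii),
\[
a(c)\le\area(\Sigma_1)\le C\tau^2d^2=o(R^2).
\]
Regard $\Sigma_1$ as a surface in $\Sp^2(R)\times\R\subset\R^4$. Its mean curvature vector in $\R^4$ has length at most $2/R$. The isoperimetric inequality of Michael and Simon \cite{MS} gives $\sqrt a\le C(l+a/R)$. The last term can be absorbed, so $\sqrt a\le Cl$.

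By the coarea formula and the Cauchy--Schwarz inequality, for almost every $c$,
\[
a'\ge l\ge\frac{\sqrt a}{C},\qquad 2F_1\,a'\ge l^2\ge\frac aC .
\]
The first inequality gives $a(1/2)\ge1/C$. Integrating the second from $1/2$ to $1$ then gives
\[
\frac1{CF_1}\le\log\frac{\area(\Sigma_1)}{a(1/2)}\le C\log d .
\]
Since $\eta/\tau=o(1/\log d)$, the second assertion follows from \eqref{Fj}.
\end{proof}

\subsection{The case of several clusters}

Suppose that $m\ge2$. Then $s_1=-s_m\le-2\tau$.

The rotations of the sphere that preserve the great circle $Y$ are generated by a Killing field $K$. In the coordinate $w$, its components are the real and imaginary parts of $K(w)=\cosh(w-i\pi/2)$. This field is invariant under $\rho_Y$, so its fluxes out of $\Sigma_1$ through $\gamma_1$ and $\rho_Y\gamma_1$ are equal. Their sum is zero, so each is zero:
\[
\oint_{|w-p_1|=\tau}\left(\lambda^2W\,K\cdot\mathbf n-\frac{(K\cdot\nabla f)(\mathbf n\cdot\nabla f)}{W}\right)|dw|=0 .
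\]

Now $\lambda^2W=\lambda^2+\frac12|\nabla f|^2+O(\lambda^{-2}|\nabla f|^4)$. The integral of $\lambda^2K\cdot\mathbf n$ vanishes, because $K$ preserves area on the sphere. The terms quadratic in $\nabla f$ add up to $-2\operatorname{Im}\oint(f_w)^2K\,dw$. On the circle we have $|K|\le C\cosh s_1$ and $|\nabla f|\le C/\tau$. Therefore
\[
\operatorname{Im}\oint(f_w)^2K\,dw=O(d^{-2}\tau^{-3})\cosh s_1 .
\]
Replace $f$ by the harmonic function $f_0=\theta-\sum_jq_jG_j$. By Lemma~\ref{green}, this changes the gradient by $O(\eta/\tau^2)$. The residue theorem gives
\begin{equation}\label{res}
\operatorname{Re}\operatorname{Res}_{p_1}\bigl((\partial_wf_0)^2K\bigr)=O(\eta/\tau^2)\cosh s_1 .
\end{equation}

Near $p_1$ we may write $f_0=q_1\log|w-p_1|+\psi$ with $\psi$ harmonic. The residue is
\[
\tfrac14q_1^2\sinh s_1+q_1\psi_w(p_1)\cosh s_1 .
\]
Both $\theta$ and $G_1+\log|w-p_1|$ are even in $s-s_1$, so
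\[
2\operatorname{Re}\psi_w(p_1)=\psi_s(p_1)=-\sum_{j\ge2}q_j\,\partial_sG_j(p_1).
\]
Hence \eqref{res} becomes
\begin{equation}\label{force}
q_1^2\tanh|s_1|+2q_1\sum_{j\ge2}q_j\,\partial_sG_j(p_1)=O(\eta/\tau^2).
\end{equation}

By \eqref{online}, $0<\partial_sG_j(p_1)\le C/\tau$ for $j\ge2$. By Lemma~\ref{flux}, the left side of \eqref{force} is therefore at least $\tau/(C\log^2d)-C\eta/\tau^2$. This gives
\[
\tau^3\le Cd^{-\beta}\log^2d ,
\]
which contradicts \eqref{tau}.

\subsection{The case of a single cluster}

Suppose that $m=1$. Then $p_1=i\pi/2$ lies on the equator. Put $q=q_1$ and $\zeta=(w-p_1)/\sqrt\eta$. By Lemma~\ref{flux}, $\sqrt\eta=o(q)$. So Lemma~\ref{green} gives a number $b=b_n$ such that
\begin{equation}\label{annulus}
f=b+q\bigl(\log|\zeta|+o(1)\bigr)\qquad\text{on }\tfrac1{10}\le|\zeta|\le10 ,
\end{equation}
where the error tends to zero in $C^2$ as a function of $\zeta$.

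Since $U$ lies above $\rho_YU$ over the circle $|\zeta|=1/10$, we have $b>2q$. It follows that $f>-b$ on the annulus, and that $|f|<b$ on its inner circle. By the maximum principle, $|z|<b$ on the part of $S$ over $|\zeta|\le1/10$. Hence
\[
\Sigma=S\cap\{|\zeta|\le10,\ |z|\le b\}
\]
is a compact embedded minimal surface bounded by $\gamma\cup\rho_Y\gamma$, where $\gamma$ is the level curve $\{f=b\}$ in the annulus. The surface $\Sigma$ contains $P$, is invariant under $\mu$, and meets the planes $z=\pm b$ transversally. It is connected, because a component with only one boundary curve would be horizontal.

Use Fermi coordinates $(x,y)$ on the sphere, where $x$ is signed distance from $Y$, and $y$ is arclength along $Y$ measured from $p_1$. The maps $y\mapsto2y_0-y$ are isometries, and $\mu$ is $y\mapsto-y$. By \eqref{annulus}, the curve $\gamma$ is $C^2$-close to a circle after rescaling. So $\gamma$ and $\rho_Y\gamma$ are strictly convex in the coordinates $(x,y)$, and both are symmetric about $y=0$.

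We apply Alexandrov reflection, as in Schoen \cite{Sch}. The surface $\Sigma$, together with the horizontal disks bounded by $\gamma$ and $\rho_Y\gamma$, encloses a region $T$. Decrease $y_0$ from $\max_\Sigma y$ toward $0$, and reflect $\Sigma\cap\{y>y_0\}$ in $\{y=y_0\}$. At first this part of $\Sigma$ is a graph in the $y$-direction, and its reflection lies in $T$.

As long as $y_0>0$, the reflected boundary curves lie in the interiors of the two horizontal disks. Also, $\partial_y$ is transverse to $\Sigma$ along $\partial\Sigma\cap\{y>0\}$. So the process can stop at a positive $y_0$ only if the reflected surface is tangent to $\Sigma$, from one side, at a point with $|z|<b$, possibly on $\{y=y_0\}$. By the strong maximum principle or its boundary version, $\Sigma$ would then be symmetric about $\{y=y_0\}$. But $\partial\Sigma$ is not.

Thus $\Sigma\cap\{y>0\}$ is a graph in the $y$-direction. In particular, it meets $Y^+=\{x=z=0\}$ at most once. By symmetry $P$ has at most three points. This contradicts Theorem~\ref{structure}(i), and the proof of Theorem~\ref{confine} is complete.\qed

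\section{Existence and Embeddedness}

\begin{theorem}\label{main}
Let $g\ge1$ and $h>\pi/2$. There is a connected, complete, properly embedded minimal surface $N\subset\R^3$, invariant under $\sigma_{2h}$, with the following properties.
\begin{enumerate}
\item[(i)] The quotient $N/\sigma_{2h}$ is orientable and has genus $g$ and two ends. Outside a cylinder about $Z$, the surface $N$ consists of two multigraphs asymptotic to the two halves of $H$.
\item[(ii)] $N\cap H=Z\cup\bigcup_{j\in\Z}\sigma_{jh}X$, and $N\cap\{z=h\}=\sigma_hX$.
\item[(iii)] $N$ meets $Y$ in exactly $2g+1$ points, and does so orthogonally.
\item[(iv)] $\sigma_tN=N$ only if $t\in2h\Z$.
\end{enumerate}
Conversely, if $0<h\le\pi/2$, then no $\sigma_{2h}$-invariant, properly embedded minimal surface satisfies {\rm(i)} and {\rm(ii)}.
\end{theorem}

The converse is due to Hoffman and White \cite[\S3]{HW2}. They prove that if $h\le\pi/2$, then a properly immersed, $\sigma_{2h}$-invariant minimal surface that is asymptotic to $H$ and meets some horizontal plane in a line is $H$ itself.

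For existence we take a limit of the surfaces $\widehat M=\widehat M_n$. We first show that the convergence is smooth and of multiplicity one. The genus and the other properties are then inherited from the $\widehat M_n$.

\subsection{The limit surface}

Use geodesic polar coordinates $(r,\theta)$ about $O$ to identify the hemisphere $s<0$ with a disk in $\R^2$. The metrics converge smoothly to the Euclidean metric of $\R^3$, and $\lambda\to r$. The helicoid $H$ and the motions $\sigma_t$ become their Euclidean namesakes.

By Theorems~\ref{structure} and~\ref{confine}, $\bar S\cap\{\lambda\ge\Lambda\}$ consists of two flat graphs. So for fixed $r_0>\Lambda$, the boundary of $S\cap\{r\le r_0\}$ has bounded length, and Lemma~\ref{basic}(iii) bounds its area. The $\widehat M_n$ therefore have locally bounded area and locally bounded genus.

We apply White's compactness theorem \cite[Theorem~1.1]{W}. It states that properly embedded surfaces with locally bounded area and genus, minimal for smoothly converging metrics, converge subsequentially to a smooth, properly embedded minimal surface. On each component of the limit, the convergence is either smooth with multiplicity one, or smooth with some greater multiplicity away from a discrete set. Call the limit $N$. It is complete, is invariant under $\sigma_{2h}$, and contains $Z$ and the lines $\sigma_{jh}X$.

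Extend $u=\theta-f$ by reflection to all values of $\theta$. It becomes odd and $2h$-periodic in $\theta$, with $|u|\le\pi$. The part of $\widehat M_n$ where $\lambda\ge\Lambda$ is the multigraph $z=\theta-u$ together with its image under $\rho_Z$. Hence
\[
N\cap\{r>\Lambda\}=E\cup\rho_ZE ,
\]
where $E$ is the multigraph $z=\theta-u_\infty$ of a smooth limit $u_\infty$ of the functions $u$.

The interior estimates that gave \eqref{interior} show that, in the variables $(\log r,\theta)$, the derivatives of $u_\infty$ are bounded for large $r$, and $\Delta u_\infty=O(r^{-2})$. Any limit of translates of $u_\infty$, as $r\to\infty$, is thus a bounded entire harmonic function that vanishes on $\theta=0$. It must be zero. So $u_\infty$ and its derivatives tend to zero as $r\to\infty$. For large $r$, then, $E$ and $\rho_ZE$ are embedded, disjoint, and asymptotic to the two halves of $H$. In particular, $N$ has multiplicity one there.

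The function $r^2$ is strictly subharmonic on $N$. So $N/\sigma_{2h}$ has no compact component, and $r$ is unbounded on every component of $N$. The line $X$ joins $E$ to $\rho_ZE$. Hence $N$ is connected, and the convergence is smooth with multiplicity one everywhere.

\subsection{The genus of the quotient}

The motion $\sigma_{2h}$ preserves the upward normal of $E$, so $N/\sigma_{2h}$ is orientable. Fix $r_0$ large. The part of $N/\sigma_{2h}$ where $r\ge r_0$ consists of two annular ends.

The closed surface $\widehat M_n/\sigma_{2h}$ has Euler characteristic $\chi(M_n)=-4g$. By Theorem~\ref{confine}, it is the union of two annuli, the piece where $r\le r_0$, and the image of that piece under $\mu$. The piece therefore has Euler characteristic $-2g$.

For large $n$ this piece is diffeomorphic to $(N/\sigma_{2h})\cap\{r\le r_0\}$, which is connected and orientable and has two boundary curves. Its genus is therefore $g$. This proves (i). In particular, $N$ is neither $H$ nor a plane.

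\subsection{The lines and the period}

Let $p$ be a point of $N\cap H$ that is not on $Z$ or on any of the lines $\sigma_{jh}X$. By Lemma~\ref{basic}(i), the $\widehat M_n$ are disjoint from $H$ near $p$. So $N$ touches $H$ from one side at $p$, and the maximum principle gives $N=H$, a contradiction.

By the maximum principle, $\widehat M_n$ meets the level $z=h$ only in $\sigma_hX$. The same argument, with that level in place of $H$, shows that this is also true of $N$. This proves (ii).

By Theorem~\ref{confine}, $\widehat M_n$ meets $Y$ in exactly $2g+1$ points of the hemisphere $s<0$. These points stay in a bounded region, and the intersections are orthogonal. Since the convergence is smooth with multiplicity one, they converge to $2g+1$ distinct points at which $N$ meets $Y$ orthogonally. Near any point of $N\cap Y$, the surface $\widehat M_n$ is a $\rho_Y$-invariant disk, which must contain a fixed point of $\rho_Y$. So $N\cap Y$ has no other points. This proves (iii).

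Finally, suppose that $\sigma_tN=N$. Then $\sigma_t$ preserves $N\cap H$, so $t\in h\Z$ by (ii). If $t$ were an odd multiple of $h$, then $\sigma_h$ would map $N\cap\{z=0\}$ onto the line $N\cap\{z=h\}$. But by (iii), the set $N\cap\{z=0\}$ contains points that are not on $X$. This proves (iv), and with it Theorem~\ref{main}.\qed

\begin{remark}
We do not prove that $N$ is determined by $g$ and $h$, or that it can be chosen to vary continuously with $h$. In particular, we do not know whether our surfaces continue the families of \cite{TW}. Freese \cite{F} conjectures that there is more than one translation-invariant helicoid of genus two.
\end{remark}

\end{document}
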